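\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ma}{ma}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\ad}{ad}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ii}{\mathfrak{i}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{main-theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Faithful Algebraic Actions of the Mapping Class Group]{Asymptotically Sharp Lower Bounds for Faithful Algebraic Actions of the Mapping Class Group}
\author{Claude}
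\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K20; Secondary 14J50, 37P20}
\keywords{mapping class group, automorphisms of varieties, $p$-adic method}

\begin{document}

\begin{abstract}
Cantat and Xie showed that the least dimension $\ma(g)$ of a complex variety on which a finite-index subgroup of the genus $g$ mapping class group acts faithfully lies between $2g-1$ and $6g-6$. We prove that $\ma(g)/g$ tends to $6$, so the $\SL_2$-character variety is asymptotically optimal. Commutation relations between Dehn twists force linear independence among their $p$-adic vector fields. In the large genus limit these vector fields determine a local system, and the relations force its rank to be at least $3$.

We also prove that $\ma(g)\ge 3g-3$ in every genus $g\ge2$, with a similar bound for braid groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

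Let $\Sigma=\Sigma_{g,r}^b$ be a compact connected oriented surface of genus $g$, with $r$ marked points and $b$ boundary circles, and let $\Mod(\Sigma)$ be its mapping class group. We write $\Sigma_g$ when $r=b=0$. A \emph{variety} will be an irreducible complex quasi-projective variety. For a group $G$, let $\ma(G)$ be the least dimension of a variety on which some finite-index subgroup of $G$ acts faithfully by automorphisms. Put $\ma(g)=\ma(\Mod(\Sigma_g))$.

For $g\ge2$, a finite-index subgroup of $\Mod(\Sigma_g)$ acts faithfully on the variety of $\SL_2(\CC)$-characters of $\pi_1(\Sigma_g)$, which has dimension $6g-6$. The question is how much smaller a faithful action can be. Cantat--Xie \cite{CX} introduced $\ma(g)$ and used $p$-adic analysis to show that
\[
  2g-1\le \ma(g)\le 6g-6 .
\]
We know of no later improvement. Their method was developed for nilpotent groups by Abboud \cite{Abb}. Popov \cite{P1,P2} asked for such minimal dimensions for general groups, and obtained the upper bound $3n-1$ for the braid group $B_n$.

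More is known about linear actions of the full group $\Mod(\Sigma_g)$. Korkmaz \cite{Ko} showed that a faithful one has dimension at least $3g-2$ for $g\ge3$. Brevidelli \cite{B1} raised this to $4g-3$ for $g\ge7$, and has since studied dimensions up to $g(g-1)$ \cite{B2}. The first two bounds depend on the eigenspaces of Dehn twists and on the braid relation. Neither tool is available for a nonlinear action of a finite-index subgroup.

In this article we determine the asymptotics of $\ma(g)$.

\begin{main-theorem}[Theorem~\ref{thm:main-real}]\label{thm:main}
For every $\varepsilon>0$ there is $g_0$ with the following property. If $g\ge g_0$ and a finite-index subgroup of $\Mod(\Sigma_g)$ acts faithfully by automorphisms on a variety $X$, then $\dim X\ge(6-\varepsilon)g$. Hence
\[
  \lim_{g\to\infty}\frac{\ma(g)}{g}=6 .
\]
\end{main-theorem}

\begin{remark}
The number $g_0$ does not depend on the subgroup. It comes from a compactness argument, and we give no estimate for it. We do not prove the exact equality $\ma(g)=6g-6$.
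\end{remark}

The first step of the proof already improves the bound of Cantat--Xie for every $g\ge3$.

\begin{main-theorem}[Corollary~\ref{thm:pants-real}]\label{thm:pants}
We have $\ma(\Mod(\Sigma_{g,r}^b))\ge 3g-3+r+b$. In particular, $\ma(g)\ge3g-3$ and $\ma(B_n)\ge n-2$.
\end{main-theorem}

Our starting point is the main idea of \cite{B1}. Call curves $a_1,\dots,a_n,b_1,\dots,b_n$ a \emph{dual family} if their geometric intersection numbers satisfy
\begin{equation}\label{eq:dual}
  i(a_j,b_k)=0\iff j\ne k .
\end{equation}
Brevidelli turns the commutation relations of such a family into annihilation relations between matrices, and these into linear independence. A related argument for matrices is due to Ab\'ert \cite{Ab}. The $p$-adic method attaches a vector field $M_a$ to each Dehn twist, and we carry out the argument for these vector fields. A pants decomposition then gives Theorem~\ref{thm:pants}. We also adapt the use of commuting non-solvable subgroups in \cite{B1,KS}. This shows that the relations usually survive modulo the vector fields of a large disjoint subsurface.

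Gaining the remaining factor of $2$ takes a new argument. Its model is the character variety. There the tangent space is $H_1(\Sigma_g;L)$ for a local system $L$ of rank $3$, and $M_a$ is the curve $a$ weighted by a vector fixed by its monodromy \cite{G1}. We recover a similar picture from any sequence of faithful actions whose dimensions grow more slowly than $6g$.

To do so, we record the linear dependencies among the $M_a$, average over the cosets of the subgroup, and let $g\to\infty$. The result is a random family of vectors indexed by the curves of a surface of infinite genus. The self-similarity of this surface produces a local system $L$, and each handle costs at least twice its expected rank. If the rank is at most $2$ then $L$ is triangular. In that case a suitable dual family spans too small a space, which is a contradiction.

\subsection{Outline of the Paper}

Section~\ref{sec:background} contains the facts we need on mapping class groups and $p$-adic flows, and constructs the dual family just mentioned. Section~\ref{sec:commutation} treats commutation relations among vector fields and proves Theorem~\ref{thm:pants}. The local system is built in \S\ref{sec:random}, which makes no reference to varieties. We deduce Theorem~\ref{thm:main} in \S\ref{sec:main}.

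\section{Background Results on Mapping Class Groups and their Actions}
\label{sec:background}

\subsection{Curves \& Subsurfaces}

Curves are essential simple closed curves up to isotopy. Two curves are \emph{disjoint} if $i(a,b)=0$, and they \emph{intersect} otherwise. The Dehn twist about $a$ is $T_a$. A \emph{block} is a compact connected subsurface of the interior with exactly one boundary component. We use the change of coordinates principle freely, as well as the following facts. Our general reference is \cite{FM}.

\begin{enumerate}
\item \textbf{Powers of twists.} For $n\ge2$, the classes $T_a^n$ and $T_b^n$ commute if $a$ and $b$ are disjoint. Otherwise they generate a free group of rank $2$.
\item \textbf{Inclusions.} If the complement of a block $P\subset\Sigma_g$ has positive genus, then $\Mod(P)\to\Mod(\Sigma_g)$ is injective.
\item \textbf{Four-holed spheres.} Let $U$ be an essential four-holed sphere, and let $x,y\subset U$ satisfy $i(x,y)=2$. Then $\langle T_x,T_y\rangle$ is free of rank $2$. Every nontrivial element of its commutator subgroup is pseudo-Anosov on $U$.
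\item \textbf{Iteration.} Let $f$ be supported on $U$ and pseudo-Anosov there. If neither $a$ nor $b$ can be isotoped off $U$, then $f^n(a)$ intersects $b$ for large $n$. Indeed, the orbits of $f$ in the arc and curve graph of $U$ go to infinity \cite{MM}.
\end{enumerate}

For a block $P$, call a subgroup of $\Mod(P)$ \emph{large} if it is not contained in the central subgroup $\langle T_{\partial P}\rangle$. The next lemma is standard.

\begin{lemma}\label{lem:large}
Let $P$ have genus at least $2$, and let $\Delta\le\Mod(P)$ have finite index. If $N$ and $N'$ are large normal subgroups of $\Delta$, then so is $[N,N']$. In particular, $N\cap N'$ is large and $N$ is not solvable.
\end{lemma}

\begin{proof}
We work modulo $T_{\partial P}$, in the mapping class group of a once-punctured surface. An element with finitely many $\Delta$-conjugates commutes with a power of every twist. It therefore fixes every curve and is trivial. So $N$ is infinite. An infinite subgroup contains a pseudo-Anosov class or has a nonempty canonical reduction system \cite{Iv}. Since $\Delta$ preserves no multicurve, $N$ contains a pseudo-Anosov class, and so does $N'$. After conjugating one of the two classes in $\Delta$, they share no invariant foliation. High powers of them then generate a free group of rank $2$ \cite{Iv,Mc}.
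\end{proof}

\subsection{A Dual Family in Genus Twenty}

From now on $F$ is a compact surface of genus $20$ with one boundary component. Let $\pi$ be its fundamental group, based on the boundary. Put
\[
  \pi'=[\pi,\pi],\qquad \pi''=[\pi',\pi'],\qquad \bar\pi=\pi/[\pi',\pi''].
\]
The first step below is the known source of elements in the kernel of the Magnus representation of the Torelli group \cite{Su,CF}.

\begin{proposition}\label{prop:family}
There is a dual family $a_1,\dots,a_5,b_1,\dots,b_5$ of nonseparating curves in $F$ such that, suitably oriented, the $a_j$ are all conjugate in $\bar\pi$ and the $b_j$ are all conjugate in $\bar\pi$.
\end{proposition}

\begin{proof}
Let $U\subset F$ be an essential four-holed sphere with null-homologous boundary curves. We first find a class which is supported on $U$, is pseudo-Anosov there, and acts trivially on $\bar\pi$.

Take $x,y\subset U$ with $i(x,y)=2$, and let $G=\langle T_x,T_y\rangle$. This group acts trivially on $\pi/\pi'$. In the universal abelian cover $\tilde F$, the preimage of $U$ is a disjoint union of copies of $U$. These are planar, so every lift of $x$ has algebraic intersection number zero with every lift of $y$. The lifted multitwists therefore commute on $H_1(\tilde F)=\pi'/\pi''$. Thus $[G,G]$ acts trivially on $\pi'/\pi''$, and hence on $\pi''/[\pi',\pi'']$, which is a quotient of $\bigwedge^2(\pi'/\pi'')$. A group of automorphisms acting trivially on the factors of a finite normal series is solvable. So some term of the derived series of the free group $[G,G]$ acts trivially on $\bar\pi$. Any nontrivial element of that term will do.

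Now view $F$ as a rectangle in which $20$ disks, arranged in $4$ rows and $5$ columns, have been replaced by one-holed tori. In column $j$, let $U_j$ be the four-holed sphere bounded by the top three tori and a convex curve around them. Define $U_j'$ in the same way from the bottom three. The convex curve $x_j$ around the middle two tori is nonperipheral in both $U_j$ and $U_j'$.

In a neighborhood of the top row, choose a curve $a$ whose homology class has a nonzero component in each of the five tori. Choose $b$ likewise along the bottom row. Then $a$ misses $b$ and every $U_j'$, while $b$ misses every $U_j$. For homological reasons, $a$ cannot be isotoped off $U_j$, nor $b$ off $U_j'$.

Take classes $\varphi_j$ on $U_j$ and $\psi_j$ on $U_j'$ as in the first step. After replacing $\varphi_j$ by a power, $a_j=\varphi_j(a)$ intersects $x_j$, so it cannot be isotoped off $U_j'$. After replacing $\psi_j$ by a power, $b_j=\psi_j(b)$ intersects $a_j$. For $j\ne k$, the class $\varphi_j\psi_k=\psi_k\varphi_j$ takes the disjoint pair $(a,b)$ to $(a_j,b_k)$. This gives \eqref{eq:dual}.
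\end{proof}

\subsection{The Work of Cantat and Xie}
\label{sec:padic}

For a finite extension $\Bbbk$ of $\QQ_p$, let $R=\Bbbk\langle x_1,\dots,x_d\rangle$ be the Tate algebra. It consists of the power series whose coefficients tend to zero, and it is complete for the Gauss norm. The following result builds on work of Bass--Lubotzky \cite{BL}.

\begin{theorem}[Cantat--Xie, \cite{CX}]\label{thm:CX}
Let $G$ be a finitely generated group of automorphisms of a variety of dimension $d$. There are an odd prime $p$ and a finite extension $\Bbbk$ of $\QQ_p$, with valuation ring $O$, such that a finite-index subgroup of $G$ acts faithfully on $O^d$ by maps whose coordinates are elements of $R$ with coefficients in $O$.
\end{theorem}

The maps with $f(0)\equiv0 \bmod p^4$ and $Df(0)\equiv1\bmod p^2$ form a subgroup of finite index. For these we have $p^{-2}f(p^2x)\equiv x \bmod p^2$. Taking $d=\ma(\Mod(\Sigma))$, we obtain a normal subgroup $\Gamma\le\Mod(\Sigma)$ of finite index which acts faithfully on the $\Bbbk$-algebra $R$, with $\|f-1\|\le|p|^2$ in operator norm for all $f\in\Gamma$.

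Let $K$ be the fraction field of $R$, and put
\[
  \XX_0=\bigoplus_{j=1}^d R\,\partial_j\ \subset\ \XX=\bigoplus_{j=1}^d K\,\partial_j .
\]
The group $\Gamma$ acts on $\XX$ by conjugation. This action $f\mapsto f_*$ is semilinear over $K$ and preserves brackets. As in the theorem of Bell and Poonen \cite{Be,Po}, each $f\in\Gamma$ is the exponential of a vector field
\[
  \xi_f=\log f=\lim_{n\to\infty}p^{-n}(f^{p^n}-1)\in\XX_0 .
\]
Hence $f_*\xi_h=\xi_{fhf^{-1}}$, and $[\xi_f,\xi_h]=0$ if and only if $f$ and $h$ commute.

Call a $\Bbbk$-subspace $\ii\subset\XX$ \emph{closed} if $\ii\cap\XX_0$ is closed in the Banach space $\XX_0$. Every $K$-subspace is closed, being cut out by linear equations with coefficients in $R$.

\begin{lemma}\label{lem:BCH}
Let $\Delta\le\Gamma$, and let $\ii\subset\XX$ be a closed $\Delta$-invariant $\Bbbk$-subspace. Then $\ii\cap\XX_0$ is stable under $\ad\xi_f$ for $f\in\Delta$. The set
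\[
  \Delta(\ii)=\{f\in\Delta:\xi_f\in\ii\}
\]
is a normal subgroup of $\Delta$. It contains $[f,h]$ whenever $f,h\in\Delta$ and $[\xi_f,\xi_h]\in\ii$.
\end{lemma}

\begin{proof}
For $\eta\in\XX_0$ we have $[\xi_f,\eta]=\lim p^{-n}(f_*^{p^n}\eta-\eta)$, which gives the first claim. The Campbell--Hausdorff formula \cite[Chapter~6]{DDMS} writes $\xi_{fh}-\xi_f-\xi_h$ and $\xi_{[f,h]}$ as convergent series. Up to rational coefficients, their terms are obtained from $[\xi_f,\xi_h]$ by applying $\ad\xi_f$ and $\ad\xi_h$ repeatedly. The other claims follow.
\end{proof}

\section{Commutation Relations among Vector Fields}
\label{sec:commutation}

Keep the notation of \S\ref{sec:padic}. Fix a multiple $\nu\ge2$ of the index of $\Gamma$, and set $M_a=\xi_{T_a^\nu}$. Then
\begin{equation}\label{eq:twists}
  f_*M_a=M_{f(a)}\quad(f\in\Gamma),\qquad\qquad [M_a,M_b]=0\iff i(a,b)=0 .
\end{equation}
For a set $\mathcal A$ of curves, let $D(\mathcal A)\subset\XX$ be the $K$-span of the $M_a$ with $a\in\mathcal A$. If $B$ is a union of disjoint blocks, possibly empty, then $D(B)$ is the span for the set of nonseparating curves in $B$. By \eqref{eq:twists} and Lemma~\ref{lem:BCH}, the space $D(B)$ is stable under brackets.

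The next lemma takes the place of the annihilation relations of \cite{B1}.

\begin{lemma}\label{lem:annihilation}
Let $a,b$ be curves and $\mathcal A,\mathcal B$ sets of curves, all in the complement of $B$. Suppose that every curve of $\mathcal B$ is disjoint from every curve of $\mathcal A\cup\{a\}$, and that $b$ is disjoint from every curve of $\mathcal A$. If
\[
  M_a\in D(\mathcal A)+D(B)\qquad\text{and}\qquad M_b\in D(\mathcal B)+D(B),
\]
then $[M_a,M_b]\in D(B)$.
\end{lemma}

\begin{proof}
Write $M_a=\sum_j u_jM_{a_j}+\eta$, where $u_j\in K$, $a_j\in\mathcal A$, $\eta\in D(B)$, and the $M_{a_j}$ are independent modulo $D(B)$. Let $s$ be a curve of $\mathcal B$, a nonseparating curve of $B$, or the curve $b$. Then $M_s$ commutes with each $M_{a_j}$, and $[M_s,\eta]\in D(B)$. Therefore
\[
  [M_s,M_a]\equiv\sum_j M_s(u_j)\,M_{a_j}\pmod{D(B)} .
\]
In the first two cases the left side vanishes. So $D(\mathcal B)+D(B)$ annihilates every $u_j$. In particular $M_b(u_j)=0$, and we conclude by taking $s=b$.
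\end{proof}

\begin{corollary}\label{cor:dual}
Let $a_1,\dots,a_n,b_1,\dots,b_n$ be a dual family in the complement of $B$, with $[M_{a_j},M_{b_j}]\notin D(B)$ for all $j$. Then the ranks of the families $(M_{a_j})$ and $(M_{b_j})$ in $\XX/D(B)$ add up to at least $n$.
\end{corollary}

\begin{proof}
Choose $I$ so that $(M_{a_j})_{j\in I}$ is a basis for the span of the first family modulo $D(B)$. For $k\notin I$, apply Lemma~\ref{lem:annihilation} to $a_k$ and $b_k$, with $\mathcal A=\{a_j:j\in I\}$ and $\mathcal B=\{b_j:j\notin I,\ j\ne k\}$. It gives $M_{b_k}\notin D(\mathcal B)+D(B)$. So the $M_{b_k}$ with $k\notin I$ are independent modulo $D(B)$.
\end{proof}

\begin{corollary}[Theorem~\ref{thm:pants}]\label{thm:pants-real}
We have $\ma(\Mod(\Sigma_{g,r}^b))\ge 3g-3+r+b$.
\end{corollary}

\begin{proof}
We may assume $n=3g-3+r+b$ is positive. Complete a pants decomposition $a_1,\dots,a_n$ to a dual family, and repeat the previous proof with $B=\emptyset$. The $a_j$ are now mutually disjoint, so we may add $\mathcal A$ to $\mathcal B$. It follows that the $M_{a_j}$ with $j\in I$ and the $M_{b_k}$ with $k\notin I$ are jointly independent in $\XX\cong K^d$.
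\end{proof}

We now show that the hypothesis of Corollary~\ref{cor:dual} rarely fails, whatever the genus of $B$. Counting commuting non-solvable subgroups goes back to \cite{KS}. The use of normal subgroups to isolate one almost faithful factor is taken from \cite{B1}.

\begin{proposition}\label{prop:rare}
Let $\Sigma=\Sigma_g$, and let $B$ be a union of disjoint blocks, one of which has positive genus. Let $P$ be a block disjoint from $B$, containing disjoint blocks $P_1,\dots,P_n$ of genus at least $2$. Suppose that each $P_j$ contains intersecting curves $a_j,b_j$ with $[M_{a_j},M_{b_j}]\in D(B)$. Then $n^2\le d$.
\end{proposition}

\begin{proof}
We may assume $n\ge1$. Letting $s$ range over the nonseparating curves of $B$, put
\[
  C=\{u\in K: M_s(u)=0\ \ \forall s\},\qquad
  \ee=\{\eta\in D(B):[M_s,\eta]=0\ \ \forall s\}.
\]
Elements of $\ee$ annihilate the field $C$, so $\ee$ is a Lie algebra over $C$.

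Elements of $\ee$ which are independent over $C$ are independent over $K$. Indeed, take a shortest $K$-linear relation, with one coefficient equal to $1$. Bracketing with the $M_s$ shows that all its coefficients lie in $C$. Thus $\dim_C\ee\le d$. Moreover, every $C$-subspace $\ii\subset\ee$ equals $K\ii\cap\ee$, and so is closed.

Let $\mathfrak r$ be the solvable radical of $\ee$. Let $\ii_1,\dots,\ii_t$ be the kernels of the maps from $\ee$ to the simple factors of $\ee/\mathfrak r$. The group $\Gamma\cap\Mod(P)$ fixes each $M_s$, so it acts on $\ee$ by semilinear automorphisms. It preserves $\mathfrak r$, and a finite-index subgroup $\Delta$ preserves each $\ii_l$.

Put $\Delta_j=\Delta\cap\Mod(P_j)$ and $N_j=\Delta_j(\ee)$. We have $[M_{a_j},M_{b_j}]\in\ee$. By Lemma~\ref{lem:BCH}, the group $N_j$ contains $[T_{a_j}^m,T_{b_j}^m]$ for some $m\ge2$. This commutator is not central, so $N_j$ is large in $\Mod(P_j)$. By Lemma~\ref{lem:large} it is not solvable. In particular, $\Delta(\ee)$ is large in $\Mod(P)$.

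On the other hand $\Delta(\mathfrak r)$ is solvable, by Lemma~\ref{lem:BCH} applied to the derived series of $\mathfrak r$. It is the intersection of $\Delta(\ee)$ with all the $\Delta(\ii_l)$. So Lemma~\ref{lem:large} gives an ideal $\ii=\ii_l$ with $\Delta(\ii)\le\langle T_{\partial P}\rangle$.

Let $\hh_j\subset\ee$ be the $C$-subalgebra generated by the $\xi_f$ with $f\in N_j$. It is $\Delta_j$-invariant, and the $\hh_j$ commute with one another. Suppose a term of the derived series of $\hh_j$ lay in $\ii$. By Lemma~\ref{lem:BCH}, the corresponding term for $N_j$ would lie in the cyclic group $\Delta(\ii)$, which is impossible. So each $\hh_j$ has non-solvable image in $\ee/\ii$.

The simple algebra $\ee/\ii$ embeds in a simple factor $\mathfrak s$ of $(\ee/\ii)\otimes_C\overline C$. Thus $\mathfrak s$ contains $n$ commuting non-solvable subalgebras. Their Levi subalgebras span a semisimple subalgebra of rank at least $n$. A simple Lie algebra of rank $k$ has dimension at least $k^2$, so $n^2\le\dim\mathfrak s\le d$.
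\end{proof}

\section{Random Configurations in Infinite Genus}
\label{sec:random}

Call an oriented surface \emph{tame} if it is connected, has one end, has infinite genus, and has no compact boundary component. We begin by attaching the surface $F$ of Proposition~\ref{prop:family} to a tame surface.

Choose disjoint arcs $\epsilon_1,\dots,\epsilon_{40}$ which cut $F$ into a disk. Their endpoints divide $\partial F$ into $80$ \emph{segments}. Inside each segment choose four disjoint closed intervals. Call these intervals $e_1,\dots,e_{320}$ the \emph{gates}, and let $q_i$ be the midpoint of $e_i$.

Let $S$ be a tame surface with $320$ boundary lines. For example, take a plane and $320$ closed half-planes, and join each half-plane to the plane by a sequence of tubes going to infinity. Glue $e_i$ to an interval in the $i$th boundary line, respecting orientations. The result is a tame surface
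\[
  Y=S\cup F .
\]

A \emph{configuration} is a family of vectors $(v_a)$, indexed by the nonseparating curves of $Y$, in a vector space over an algebraically closed field of characteristic zero. Its \emph{rank function} assigns to each finite set of curves the dimension of the span of their vectors. A pointwise limit of rank functions is again one, as we see by taking an ultraproduct. So the rank functions form a compact metrizable space $\Omega$.

For $A\subset Y$, let $V(A)$ be the span of the $v_a$ for which $a$ has a representative in $A$. Put $\overline V=V(Y)/V(S)$, and let $\bar v_a$ be the image of $v_a$ in $\overline V$. Given a probability measure on $\Omega$, we write
\[
  H(A)=\mathbb E\dim V(A),\qquad H(A\mid A')=\mathbb E\dim\frac{V(A)+V(A')}{V(A')} .
\]
These dimensions are Borel functions of the rank function. The goal of this section is the following.

\begin{proposition}\label{prop:six}
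Let $\PP$ be a Borel probability measure on $\Omega$, and let $c>0$. Assume the following.
\begin{enumerate}
\item $\PP$ is invariant under homeomorphisms with compact support in the interior of $Y$.
\item $H(Z)\le ck$ for every block $Z\subset Y$ of genus $k$.
\item Almost surely, for every dual family $a_1,\dots,a_n,b_1,\dots,b_n$ of nonseparating curves in $F$, the ranks of $(\bar v_{a_j})$ and $(\bar v_{b_j})$ add up to at least $n$.
\end{enumerate}
Then $c\ge6$.
\end{proposition}

We fix such a measure for the rest of the section.

\subsection{Cutting along an Arc}

A \emph{cut pair} $(A,e)$ consists of a tame subsurface $A\subset Y$ and a compact arc $e$ properly embedded in $A$, such that cutting $A$ along $e$ gives a tame surface. The endpoints of $e$ then lie on different boundary lines of $A$, since otherwise the cut would create a compact boundary component.

A \emph{standard triple} $(Z,Z',e)$ consists of blocks $Z\subset\operatorname{int}Z'$ and an arc $e$ crossing each of them in a single properly embedded arc, such that $Z\setminus e$ and $Z'\setminus(Z\cup e)$ are connected.

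\begin{lemma}\label{lem:exhaust}
The interior of a tame surface $A$ is an increasing union of blocks, eventually containing any given compact subset. If $(A,e)$ is a cut pair, then:
\begin{enumerate}
\item these blocks can be chosen to meet $e$ in a single arc which does not separate them;
\item if $Z\subset A$ is any block meeting $e$ in this way, then $(Z,Z',e)$ is standard for all large enough blocks $Z'$ of the exhaustion.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a compact connected subsurface $Z_0\subset A$ containing a neighborhood of a given compact subset of the interior, and a neighborhood of $e$ if there is an arc. As $A$ has one end, we may absorb the bounded complementary components and assume $A\setminus Z_0$ is connected. Every component of $\partial Z_0$ is adjacent to $A\setminus Z_0$, since $\partial A$ has no compact component. Join these components by a tree in $A\setminus Z_0$, with one leaf on each, and add a neighborhood of the tree to $Z_0$. The boundary is now connected. Removing a thin collar gives a block that meets $e$ in one arc. This arc is nonseparating once the block contains a curve crossing $e$ exactly once. This proves the first claim and (1).

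For (2), note that $A\setminus Z$ is connected and that $e\setminus Z$ consists of two arcs. Each component of $A\setminus(Z\cup e)$ is adjacent to a side of one of these arcs. It therefore contains a ray of $\partial A$ and is unbounded. The cut surface has one end, so there is only one component. Hence the four sides of the two arcs can be joined by paths in $A\setminus(Z\cup e)$. Once $Z'$ contains such paths, $Z'\setminus(Z\cup e)$ is connected.
\end{proof}

The next lemma is the point where infinite genus is used. It is a linear analogue of the contraction argument for exchangeable random variables; see \cite[Chapter~1]{Ka}.

\begin{lemma}\label{lem:cut}
There is a number $\rho\le c/2$ such that $H(A\mid A\setminus e)=\rho$ for every cut pair $(A,e)$. If $(A',e)$ and $(A,e\cap A)$ are cut pairs with $A\subset A'$, then almost surely the natural map
\begin{equation}\label{eq:cut}
  V(A)/V(A\setminus e)\longrightarrow V(A')/V(A'\setminus e)
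\end{equation}
is an isomorphism.
\end{lemma}

\begin{proof}
Let $(Z,Z',e)$ be a standard triple, with $Z$ and $Z'$ of genera $j<k$. By the classification of surfaces, $j$ and $k$ determine $(Z,Z',e\cap Z')$ up to a compactly supported homeomorphism of the interior of $Y$. So
\[
  \rho(j,k)=H(Z\mid Z'\setminus e)
\]
depends only on $j$ and $k$. It is finite by hypothesis (2).

We estimate it in a model. Let $c_1,\dots,c_{2k}$ be a chain of curves: consecutive ones meet once, and the others are disjoint. Let $N[s,t]$ be a regular neighborhood of $c_s\cup\dots\cup c_t$. Then $N[1,2k]$ is a double cover of a disk branched at $2k+1$ collinear points, and the $c_i$ lie over the intervals between consecutive points. Let $e$ be the preimage of a straight arc running from the first point to the boundary, away from the other points. The triple $(N[1,2j],N[1,2k],e)$ is standard, and $N[1,2k]\setminus e$ retracts to $N[2,2k]$. Hence
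\[
  \rho(j,k)=H\big(N[1,2j]\bigm| N[2,2k]\big).
\]
This is nondecreasing in $j$ and nonincreasing in $k$. Put $\rho_j=\lim_k\rho(j,k)$ and $\rho=\lim_j\rho_j$.

The class $T_{c_1}\cdots T_{c_{2k}}$ shifts the chain by one step. So for $2j<i\le2k$ we have
\[
  \rho(j,k)\le H\big(N[1,i]\bigm| N[2,i]\big)=H(N[1,i])-H(N[1,i-1]).
\]
Summing over $i$ gives $(2k-2j)\rho(j,k)\le H(N[1,2k])\le ck$. Thus $\rho\le c/2$.

Now take $A\subset A'$ as in the statement. Let $Z$ be a block of genus $j$ in the exhaustion of $A$ from Lemma~\ref{lem:exhaust}. Letting $Z'$ run through the exhaustion of $A'$ gives $H(Z\mid A'\setminus e)=\rho_j$, by dominated convergence. Letting $Z$ grow gives $H(A\mid A'\setminus e)=\rho$, by monotone convergence. The case $A=A'$ is the first claim. So the source, the image and the target of \eqref{eq:cut} all have the same finite expected dimension. The second claim follows.
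\end{proof}

\subsection{Construction of a Local System}

We will apply Lemma~\ref{lem:cut} to countably many pairs. Fix a configuration for which all the resulting conclusions hold.

Each $(Y,e_i)$ is a cut pair. Put $L_i=V(Y)/V(Y\setminus e_i)$, and let $p_i:\overline V\to L_i$ be the projection. A \emph{chord} is an oriented simple proper arc in $F$ joining two \emph{distinct} points $q_i$ and $q_j$, up to isotopy fixing its endpoints. For such a chord $w$, let $S_w$ be the union of $S$ with a band around $w$ which meets $\partial F$ in $e_i\cup e_j$. Put
\[
  Q_w=V(S_w)/V(S)\subset\overline V .
\]

Both $(S_w,e_i)$ and $(S_w,e_j)$ are cut pairs, and cutting along either gate leaves a surface that retracts to $S$. By Lemma~\ref{lem:cut}, the maps $p_i$ and $p_j$ restrict to isomorphisms on $Q_w$. The other $p_l$ vanish on $Q_w$. In particular the $L_i$ have a common dimension $r$, and
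\begin{equation}\label{eq:rank}
  \mathbb E\,r=\rho\le c/2 .
\end{equation}

For a chord $w$ from $q_i$ to $q_j$, let $\theta_w:L_i\to Q_w$ be the inverse of $p_i$, and put $\tau_w=-p_j\theta_w:L_i\to L_j$. Define an isomorphism
\begin{equation}\label{eq:Phi}
  \Phi_w:L_i\oplus\overline V\to L_j\oplus\overline V,\qquad
  \Phi_w(u,z)=(\tau_wu,\ z+\theta_wu).
\end{equation}
Reversing $w$ replaces $\Phi_w$ by its inverse. We compose paths from right to left.

\begin{lemma}\label{lem:functor}
The assignment $w\mapsto\Phi_w$ extends to a functor on the fundamental groupoid of $F$ with base points $q_1,\dots,q_{320}$.
\end{lemma}

\begin{proof}
First let $w_{ij},w_{jl},w_{il}$ be chords bounding an embedded triangle with distinct vertices $q_i,q_j,q_l$. Thicken the triangle to a disk $P$ meeting $\partial F$ in the three gates. Then $(S\cup P,e_l)$ is a cut pair, and the cut surface retracts to $S_{w_{ij}}$. Lemma~\ref{lem:cut}, applied to $S_{w_{jl}}\subset S\cup P$, gives $Q_{w_{il}}\subset Q_{w_{ij}}+Q_{w_{jl}}$. So for $u\in L_i$ we can write
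\[
  \theta_{w_{il}}u=\theta_{w_{ij}}u'+\theta_{w_{jl}}u''.
\]
Applying $p_i$, $p_j$ and $p_l$ in turn gives $u'=u$, then $u''=\tau_{w_{ij}}u$, and then $\tau_{w_{il}}u=\tau_{w_{jl}}u''$. Thus $\Phi_{w_{il}}=\Phi_{w_{jl}}\Phi_{w_{ij}}$. Drawing a diagonal, we see that $\Phi$ also respects the relation given by an embedded quadrilateral with distinct vertices.

The chords which miss the arcs $\epsilon_s$ lie in a disk. They generate a simply connected subgroupoid, on which $\Phi$ is a functor by the triangle relation. At each endpoint of $\epsilon_s$ there is a \emph{short chord}, which is parallel to $\partial F$ and joins the two neighboring base points. The fundamental groupoid is obtained from the subgroupoid by freely adjoining one short chord for each $s$. Let $\Psi$ be the functor which agrees with $\Phi$ on these generators. It also agrees with $\Phi$ on the other short chord of $\epsilon_s$, because the two short chords are opposite sides of a quadrilateral whose remaining sides lie in the disk.

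We show that $\Psi_w=\Phi_w$ for every chord $w$, by induction on its number $n$ of crossings with the $\epsilon_s$. We use the usual surgery of arcs \cite{Ha}. Assume $n>0$. An endpoint of $w$ can be slid to an unoccupied adjacent base point of the same segment. This is done across a triangle whose third side lies in the disk, and it does not change $n$. So we may assume that each endpoint of $w$ is one of the two middle base points of its segment.

Choose $\epsilon_s$ meeting $w$, and take the crossing closest to one of its endpoints. Break $w$ at that crossing. Run the two loose ends along $\epsilon_s$, and then along $\partial F$, to the ends of the short chord there. We obtain two chords with fewer than $n$ crossings. Together with $w$ and the short chord, they bound an embedded quadrilateral with distinct vertices. Hence $\Psi_w=\Phi_w$.
\end{proof}

We thus have a representation $\Phi$ of $\pi=\pi_1(F,q_1)$ on $L_1\oplus\overline V$, of the form \eqref{eq:Phi}. It fixes $\overline V$ pointwise and induces an $r$-dimensional representation $\tau$ on $L_1$. For $\gamma\in\pi$ put
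\[
  E_\gamma=\overline V\cap\range(\Phi_\gamma-1).
\]
This space has dimension at most $r$. It does not change if $\gamma$ is inverted or conjugated.

\begin{lemma}\label{lem:cycle}
Let $\gamma\in\pi$ be freely homotopic to a nonseparating curve $a\subset F$. Then $\bar v_a\in E_\gamma$. If $\bar v_a\ne0$, then $1$ is an eigenvalue of $\tau_\gamma$.
\end{lemma}

\begin{proof}
Join $q_1$ and $q_2$ to $a$ by disjoint arcs arriving on opposite sides of $a$. Thicken the union to an annulus $P$ meeting $\partial F$ in $e_1\cup e_2$. Each boundary circle of $P$ contains a gate, so $S\cup P$ is tame. The two halves of $a$ determine chords $w,w'$ from $q_1$ to $q_2$, and we may assume $\gamma=w'^{-1}w$.

Let $e$ be an arc across $P$ which meets $w'$ once and misses $w$. Then $(S\cup P,e)$ is a cut pair, and the cut surface retracts to $S_w$. Lemma~\ref{lem:cut}, applied to $S_{w'}\subset S\cup P$, gives
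\[
  \bar v_a=\theta_wu-\theta_{w'}u'
\]
for some $u,u'\in L_1$. Since $a$ misses the gates, $p_1$ and $p_2$ kill $\bar v_a$. So $u'=u$ and $\tau_wu=\tau_{w'}u$. Therefore $\Phi_\gamma(u,0)=(u,\bar v_a)$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:six}]
The surface $F$ contains infinitely many pairwise intersecting nonseparating curves. By hypothesis (3) with $n=1$, almost surely $\bar v_a$ vanishes for at most one of them. By hypothesis (1), the probability that $\bar v_a=0$ is the same for all nonseparating $a\subset F$. So this probability is zero.

Suppose $c<6$. By \eqref{eq:rank}, we have $r\le2$ with positive probability. Choose a configuration with $r\le2$ for which all the almost sure statements above hold. By Lemma~\ref{lem:cycle}, $\tau_\gamma$ has the eigenvalue $1$ whenever $\gamma$ represents a nonseparating curve. In particular $r\ge1$.

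We claim that $\tau$ preserves a line $\ell\subset L_1$. We may assume $r=2$. Then $\tau$ and $1\oplus\det\tau$ have the same determinant, and the same trace on nonseparating curves. Take the free basis of $\pi$ dual to the arcs $\epsilon_s$. For any nonempty set of generators, some simple closed curve crosses each corresponding arc once and misses the other arcs. To find it, join the strands inside the disk without crossings, and merge distinct components by band sums inside the disk. This curve is nonseparating, as its class modulo $2$ is nonzero.

By the Vogt--Fricke trace identities \cite{G2}, a two-dimensional character of a free group is determined by the determinants of the generators and the traces of products of at most three distinct generators. One product for each set of generators suffices, in any order and with any exponents $\pm1$. Hence $\tau$ has the character of $1\oplus\det\tau$. It is therefore reducible, and the claim follows.

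Now $\Phi$ preserves the flag $0\subset\overline V\subset\ell\oplus\overline V\subset L_1\oplus\overline V$, and $\pi'$ acts trivially on its three successive quotients. So $\Phi$ kills $[\pi',\pi'']$ and factors through $\bar\pi$. Take the dual family of Proposition~\ref{prop:family}. By Lemma~\ref{lem:cycle}, the five vectors $\bar v_{a_j}$ lie in a single space $E_\gamma$, and the five vectors $\bar v_{b_j}$ lie in another. The two ranks add up to at most $2r\le4$, contradicting hypothesis (3).
\end{proof}

\section{Lower Bounds for Faithful Actions of the Mapping Class Group}
\label{sec:main}

It remains to produce a measure as in Proposition~\ref{prop:six} from a sequence of actions of small dimension. We work modulo the vector fields of a block $B$, chosen so that hypothesis (2) holds. Hypothesis (3) then comes from \S\ref{sec:commutation}.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:main-real}
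We have $\lim_{g\to\infty}\ma(g)/g=6$.
\end{theorem}

\begin{proof}
Recall that $\ma(g)\le6g-6$. If the theorem fails, there are $0<c<6$ and $\delta>0$ such that $d=\ma(g)\le(1-\delta)cg$ for infinitely many $g$. We consider only these $g$. For each of them take $\Gamma$ and the $M_a$ as in \S\ref{sec:commutation}.

Let $f\in\Mod(\Sigma_g)$ represent a uniformly random coset $\Gamma f$. By \eqref{eq:twists}, all the ranks and events below depend only on the coset. For $0\le k\le g$, let $u(k)$ be the expected dimension of $D(f(Z))$, where $Z\subset\Sigma_g$ is a block of genus $k$. This does not depend on $Z$, and $u(0)=0$.

Choose $m$ maximizing $u(m)-cm$, and fix a block $B$ of genus $m$. Then $cm\le u(m)\le d$, so
\begin{equation}\label{eq:room}
  g-m\ge\delta g .
\end{equation}
If $Z$ is a block of genus $k$ disjoint from $B$, then $B\cup Z$ lies in a block of genus $m+k$. Hence
\begin{equation}\label{eq:growth}
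  \mathbb E\dim\frac{D(f(B\cup Z))}{D(f(B))}\le u(m+k)-u(m)\le ck .
\end{equation}

By \eqref{eq:room} and Lemma~\ref{lem:exhaust}, we can choose blocks $Y_g\subset Y$ of genus less than $g-m$ which eventually contain every compact subset of the interior of $Y$. Embed $Y_g$ in $\Sigma_g\setminus B$, preserving orientation. For a nonseparating curve $a\subset Y_g$, let $v_a$ be the class of $M_{f(a)}$ in $\big(\XX/D(f(B))\big)\otimes_K\overline K$. Put $v_a=0$ for the remaining curves. Let $\PP_g$ be the law of the rank function of this configuration. Since $\Omega$ is compact and metrizable, a subsequence of the $\PP_g$ converges weakly to a probability measure $\PP$. We check the three hypotheses of Proposition~\ref{prop:six}.

\smallskip
\noindent\textbf{Hypothesis (1).} A homeomorphism $h$ with compact support in the interior of $Y$ is supported in $Y_g$ for large $g$. It then extends to $\Sigma_g$, fixing $B$. The coset $\Gamma fh$ is again uniformly distributed. So $h$ preserves $\PP_g$ for large $g$, and hence it preserves $\PP$.

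\smallskip
\noindent\textbf{Hypothesis (2).} Let $Z\subset Y$ be a block of genus $k$. By \eqref{eq:growth} and weak convergence, every finite set of nonseparating curves in $Z$ has expected rank at most $ck$ under $\PP$. Monotone convergence gives $H(Z)\le ck$.

\smallskip
\noindent\textbf{Hypothesis (3).} Fix a dual family $a_1,\dots,a_n,b_1,\dots,b_n$ of nonseparating curves in $F$, and a finite set $\mathcal S$ of nonseparating curves in $S$. The family lies in a block $F_0\subset F$ of genus $20$. The set $\mathcal S$ lies in a block $Z\subset S$ of some genus $k\ge1$. For large $g$ both blocks lie in $Y_g$.

The complement of $B\cup Z$ in $\Sigma_g$ contains a block $P$ of genus $g-m-k$. In turn, $P$ contains $t=\lfloor(g-m-k)/20\rfloor$ disjoint blocks of genus $20$. These have the form $h_1(F_0),\dots,h_t(F_0)$, where each $h_l\in\Mod(\Sigma_g)$ fixes $B\cup Z$. For each $f$ and $j$, Proposition~\ref{prop:rare} shows that at most $\sqrt d$ indices $l$ satisfy
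\[
  [M_{fh_l(a_j)},M_{fh_l(b_j)}]\in D(f(B\cup Z)).
\]
Each coset $\Gamma fh_l$ is uniformly distributed. So the probability that $[M_{f(a_j)},M_{f(b_j)}]$ lies in $D(f(B\cup Z))$ is at most $\sqrt d/t$. This tends to zero, by \eqref{eq:room} and the bound $d\le6g$.

We may therefore apply Corollary~\ref{cor:dual} with probability tending to $1$. It shows that the ranks of $(v_{a_j})$ and $(v_{b_j})$ modulo $V(Z)$ add up to at least $n$. The same then holds modulo the smaller space spanned by the $v_s$ with $s\in\mathcal S$. This last event is open and closed in $\Omega$, so it has $\PP$-probability $1$. There are countably many choices of the dual family and of $\mathcal S$. Moreover, the ranks of the two families modulo $V(S)$ are attained modulo some finite set $\mathcal S$. This proves (3).

\smallskip
Proposition~\ref{prop:six} now gives $c\ge6$, a contradiction.
\end{proof}

\end{document}
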